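\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\newcommand{\sesh}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title[Seshadri constants]{The set of $n$-dimensional Seshadri constants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The Seshadri constant of an ample divisor $L$ at $r$ points of a projective
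variety $X$ is the infimum of the ratios of the degree of a curve to its total
multiplicity at these points. We prove that the Seshadri constants at $r$ very
general points of all complex polarized varieties of dimension $n$ form a set
satisfying the descending chain condition. Its order type is at most
$\omega^n$. We also give an explicit lower bound for the gap in this set to the
right of any positive rational number. No assumption is made on the
singularities, the canonical class or the degree of $X$.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a complex projective variety, irreducible and reduced but with
arbitrary singularities, and let $L$ be an ample Cartier divisor on $X$. Choose
distinct smooth points $x_1,\dots,x_r\in X$. For a subvariety $V\subseteq X$ we
write
$$\deg V=L^{\dim V}\cdot V\,,\qquad \mu(V)=\sum_{i=1}^{r}\mult_{x_i}V\,.$$
\begin{definition}[\cite{Demailly}; \cite{PAG}, Chapter~5]
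The \emph{Seshadri constant} of $L$ at $x_1,\dots,x_r$ is
$$\eps(L;x_1,\dots,x_r)=\inf\Bigl\{\frac{\deg C}{\mu(C)}\;\Big|\;
C\subseteq X\text{ is an irreducible curve with }\mu(C)>0\Bigr\}\,.$$
\end{definition}
Equivalently, it is the largest $t$ for which $\pi^*L-tE$ is nef, where $\pi$ is
the blow up of the points and $E$ is the sum of the exceptional divisors. It
attains its maximal value when the points are very general. We denote this value
by $\eps(L;r)$.
\begin{definition}
The \emph{set of $n$-dimensional Seshadri constants} at $r$ points is
$$\sesh_{n,r}=\{\eps(L;r)\,|\,1\leq\dim X\leq n\}\,,$$
where $(X,L)$ runs over all pairs as above. We put $\sesh_{0,r}=\emptyset$.
\end{definition}
Several invariants of algebraic varieties obey a chain condition once the
dimension is fixed. Log canonical thresholds and volumes of log canonical pairs
are the best known examples (\cite{HMX}). For Seshadri constants the
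corresponding question is the following.
\begin{problem}\label{P:DCC}
Does $\sesh_{n,r}$ satisfy the descending chain condition (DCC)? In particular,
if $\eps(L;1)>1$, is the difference $\eps(L;1)-1$ bounded from below by a
positive number depending only on $\dim X$?
\end{problem}
\begin{remark}
The points must be general and $L$ must be Cartier. At special points of smooth
surfaces Seshadri constants can be arbitrarily small, by Miranda's examples
(\cite{PAG}, Example~5.2.1). The Weil divisor $\OO(1)$ on $\mathbb{P}(1,1,m)$
has Seshadri constant $1/m$ at a general point.
\end{remark}

Much is known for surfaces. K.~Oguiso (\cite{Oguiso}) showed that in a fixed
family of polarized surfaces only finitely many one-point Seshadri constants lie
below any given number smaller than $\sqrt{L^2}$. B.~Harbourne and J.~Ro\'e
(\cite{HR}) obtained a similar result for several points on a fixed surface. For
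$n=2$, $r=1$, a positive answer to Problem~\ref{P:DCC} follows from an inequality
of L.~Ein and R.~Lazarsfeld for moving curves (\cite{EL}), the Hodge index
theorem, and the fibration theorems of \cite{HK} and \cite{Nakamaye1}.

In higher dimensions the work known to us concerns inequalities. L.~Ein,
O.~K\"uchle and R.~Lazarsfeld (\cite{EKL}) proved that $\eps(L;1)\geq 1/n$, and
M.~Nakamaye (\cite{Nakamaye2}) improved their bound. J.-M.~Hwang and J.~Keum
(\cite{HK}) and F.~Ambro and A.~Ito (\cite{AI}) showed that a Seshadri constant
which is small compared with the degree comes from a fibration. In a bounded
family DCC is an easy consequence of the openness of ampleness. However,
polarized varieties of given dimension and degree are not bounded, as curves
already show. We are not aware of an earlier answer to either part of
Problem~\ref{P:DCC} for any $n\geq 3$.

Our main result solves the problem for all $n$ and $r$.
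\begin{theorem}\label{T:DCC}
The set $\sesh_{n,r}$ satisfies the descending chain condition, and its order
type is at most $\omega^n$. Every point $\tau$ of its closure satisfies
$\tau^d\in\Q$ for some $1\leq d\leq n$.
\end{theorem}
The proof occupies Section~\ref{S:DCC}. It shows that the Seshadri constant is
either close to $(\deg V/\mu(V))^{1/\dim V}$ for a given subvariety $V$ which
carries it, or is carried by a smaller subvariety of controlled degree. We use
differentiation with respect to the moving point as in \cite{EKL} and
\cite{Nakamaye2}, and the pigeonhole argument of Faltings' product theorem
(\cite{Faltings}). The main new step is Lemma~\ref{L:section}, where Siu's
dimension count (\cite{PAG}, Theorem~2.2.15) is performed on an infinitesimal
neighborhood of $V$. In Section~\ref{S:gap} we make the gaps explicit: the set
$\sesh_{n,r}$ has no point in the interval
$$\Bigl(\frac{a}{b},\ \frac{a}{b}+(2^{n+1}rab)^{-(2n+2)^{n+2}}\Bigr)$$
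for any positive integers $a$, $b$ (Theorem~\ref{T:gap}). In
Section~\ref{S:degree} we show that $\eps(L;1)$ is computed by a subvariety whose
degree is bounded in terms of $n$ and $\eps(L;1)$ alone.

\section{Descending chain condition for Seshadri constants}\label{S:DCC}

\subsection{Differentiation at the generic point}\label{SS:diff}
Let $n=\dim X$, let $K$ be an algebraic closure of the field $\C(X^r)$, and put
$Y=X_K$. The $r$ projections $X^r\to X$ define smooth points
$x_1,\dots,x_r\in Y(K)$. Seshadri constants do not change under extension of an
algebraically closed ground field, and a very general point is a geometric
generic point over a countable field of definition. Hence
$$\eps:=\eps(L;r)=\eps(L;x_1,\dots,x_r)\,,$$
where the right hand side is computed on $Y$. For the same reason the generic
Seshadri constants of polarized varieties of dimension at most $n$ over any
algebraically closed field of characteristic $0$ belong to $\sesh_{n,r}$.

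We call an irreducible subvariety $V\subseteq Y$ \emph{marked} if it contains at
least one of the points $x_i$. If $V$ is marked and $d=\dim V\geq 1$, we denote
by $\eps(V)$ the infimum of $\deg C/\mu(C)$ over all marked curves
$C\subseteq V$. Thus $\eps(V)\geq\eps(Y)=\eps$. Since $\pi^*L-\eps E$ is nef,
\begin{equation}\label{E:nef}
\deg V\geq\eps^d\mu(V)\,.
\end{equation}

A transcendence basis of $K$ over $\C$ gives commuting derivations
$\partial_1,\dots,\partial_{nr}$ of $K$. They act on the local rings of $Y$ and on
the spaces
$$H^0(Y,kL)=K\otimes_{\C}H^0(X,kL)$$
through the factor $K$. They annihilate all functions and sections pulled back
from $X$. We always trivialize $L$ by local generators pulled back from $X$, so
that the actions on sections and on functions agree. We use the multi-index
notation $\partial^b$ for $b\in\Z_{\geq0}^{nr}$. If $\p$ is any ideal in a local
ring of $Y$, the Leibniz rule gives $\partial_i\p^j\subseteq\p^{j-1}$.

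The following is the differentiation lemma of \cite{EKL} in the form that we
need.
\begin{lemma}\label{L:diff}
Let $W$ be a marked subvariety of codimension $c$, and let $\p$ be the maximal
ideal of the regular local ring $\OO_{Y,W}$.
\begin{description}
\item[(i)] Some $c$ of the derivations $\partial_i$ induce a basis of the space
dual to $\p/\p^2$.
\item[(ii)] Let $s\neq0$ be a section and $j=\ord_Ws$. Then $\partial^bs|_W=0$
whenever $|b|<j$. Moreover, $\partial^bs|_W\neq0$ for some $b$ with $|b|=j$ which
involves only the $c$ derivations from {\rm(i)}.
\end{description}
\end{lemma}
\begin{proof}
Since $W$ is marked, it dominates $X$. So $R=\OO_{Y,W}$ is a localization of
$K\otimes_{\C}F$, where $F=\C(X)$. The module $\Omega_{R/F}$ is free, and the
$\partial_i$ form a basis of its dual. The residue field $\kappa$ of $R$ is
separable over $F$, therefore the map $\p/\p^2\to\Omega_{R/F}\otimes\kappa$ is
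injective. This proves (i).

The chosen derivations act on the associated graded ring of $R$, which is a
polynomial ring $\kappa[y_1,\dots,y_c]$, as the partial derivatives with respect
to suitable $y_1,\dots,y_c$. Since the characteristic is $0$, (ii) follows.
\end{proof}
In particular, $\ord_Ws\leq\ord_{x_i}s$ if $x_i\in W$. We shall also need a
standard form of B\'ezout's inequality.
\begin{lemma}\label{L:Bezout}
Let $V\subseteq Y$ be a subvariety, and consider a set of sections of $qL|_V$.
Let $W$ be an irreducible component of their common zero locus, of codimension
$e\geq 1$ in $V$. If all these sections lie in the $p$th power of the maximal
ideal of $\OO_{V,W}$, then $p^e\deg W\leq q^e\deg V$.
\end{lemma}
\begin{proof}
General linear combinations $s_1,\dots,s_e$ of the sections form a system of
parameters of $\OO_{V,W}$. Intersect $V$ successively with the divisors of
$s_1,\dots,s_e$, and after each step discard the components not containing $W$.
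All these intersections are proper. Since $L$ is ample, the resulting cycle has
degree at most $q^e\deg V$. The coefficient of $W$ in it is the Samuel
multiplicity of the ideal $(s_1,\dots,s_e)$ (\cite{Fulton}, Section~7.1), which
is at least $p^e$.
\end{proof}

\subsection{Reduction to bounded width}\label{SS:width}
The \emph{width} of $L$ is
$$w=\sup\Bigl\{\frac{\ord_{x_1}s}{k}\;\Big|\;k\geq1,\ 0\neq s\in H^0(Y,kL)\Bigr\}\,.$$
The spaces of sections vanishing to a given order commute with field extensions.
So $w$ does not depend on $r$, and $x_1$ can be replaced by any $x_i$. Counting
jets gives $L^n\leq w^n$. Together with \eqref{E:nef} this shows that
\begin{equation}\label{E:width}
1\leq L^n\leq w^n\,,\qquad \eps\leq w\,.
\end{equation}
The next lemma is a version of the fibration results of \cite{HK} and \cite{AI}.
We include a proof.
\begin{lemma}\label{L:width}
If $w>2^{n-1}r\eps$, then $\eps\in\sesh_{n-1,1}$.
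\end{lemma}
\begin{proof}
For $t>0$ let $B_t(x_i)\subseteq Y$ be the common zero locus of all sections
$s\in H^0(Y,kL)$, $k\geq1$, with $\ord_{x_i}s>tk$. These closed sets grow with
$t$, and $B_t(x_i)\neq Y$ for $t<w$. The set $B_t(x_i)$ contains every curve $C$
through $x_i$ with $\deg C\leq t\mult_{x_i}C$.

We first reduce to $r=1$. Take $t$ with $r\eps<t<w$, and let $C$ be a marked curve
with $\deg C/\mu(C)<t/r$. If $x_i$ is the marked point at which $C$ has the
largest multiplicity, then $C\subseteq B_t(x_i)$. This proper closed subset is
defined over the field of $x_i$, so it contains no $x_j$ with $j\neq i$. Hence
$\mu(C)=\mult_{x_i}C$, and therefore $\eps\geq\eps(L;1)$. The opposite inequality
is obvious.

Now let $r=1$, $x=x_1$ and $B_t=B_t(x)$. Choose $t_0>\eps$ with $2^{n-1}t_0<w$.
The set $B_{t_0}$ contains a marked curve. Choose irreducible components
$W_i$ of $B_{2^it_0}$ which contain this curve and satisfy
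$W_0\subseteq\dots\subseteq W_{n-1}$. Their dimensions lie between $1$ and $n-1$,
so two consecutive ones coincide. We obtain a number $t>\eps$ and a marked
subvariety $V\subseteq B_t$, $1\leq\dim V<n$, which is a component of $B_{2t}$.

Let $s\in H^0(Y,kL)$ and $\ord_xs>2tk$. All derivatives of $s$ of order at most
$tk$ have order greater than $tk$ at $x$, so they vanish on $V$. By
Lemma~\ref{L:diff}, $\ord_Vs>tk$.

Let $K'$ be an algebraic closure of $K(V)$ and let $y\in V(K')$ be the
tautological point. Every section $s$ as above has order greater than $tk$ at
$y$. So every irreducible curve $\Gamma\subseteq X_{K'}$ through $y$ with
$\deg\Gamma\leq t\mult_y\Gamma$ lies in $(B_{2t})_{K'}$. The only component of the
latter set through $y$ is $V_{K'}$, hence $\Gamma\subseteq V_{K'}$. Since $V$
dominates $X$, the point $y$ is a geometric generic point of both $X$ and $V$.
Thus $\eps(L;y)=\eps<t$, and it follows that
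$$\eps=\eps(L;y)=\eps(L|_V;y)\in\sesh_{n-1,1}\,.\qedhere$$
\end{proof}

\subsection{Seshadri constant and subvarieties of bounded degree}\label{SS:descent}
For positive integers $T$, $D$, $Q$ we put
\begin{equation}\label{E:constants}
\beta=\frac{1}{4\,n!\,(2T)^nD^2Q}\,,\qquad\alpha=\frac{\beta}{16T^2}\,,\qquad
D'=\Bigl(\frac{4n}{\alpha}\Bigr)^nD\,.
\end{equation}
Theorem~\ref{T:DCC} will be deduced from the following statement.
\begin{proposition}\label{P:descent}
Suppose that $1/T\leq\eps\leq w\leq T$. Let $V$ be a marked subvariety of
dimension $d\geq1$ such that
$$\eps(V)=\eps\,,\qquad\deg V\leq D\,,\qquad\deg V-\eps^d\mu(V)\geq\frac1Q\,.$$
Then there is a marked subvariety $W\subsetneq V$ of positive dimension with
$\eps(W)=\eps$ and $\deg W\leq D'$.
\end{proposition}
Put $\eta=\beta/(8T)=2T\alpha$. We call a marked curve $C\subseteq V$
\emph{small} if $\deg C/\mu(C)<\eps+\eta$. The proof of the proposition rests on
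a section which is much more singular along all small curves than along $V$.
\begin{lemma}\label{L:section}
Under the assumptions of Proposition~\ref{P:descent}, let $k$ be sufficiently
large and divisible. Put $m=\alpha k$ and $q=k+m$. Then there is a section
$\sigma\in H^0(Y,qL)$ such that
$$\ord_V\sigma\leq Tm\,,\qquad\ord_C\sigma\geq2Tm\quad\text{for every small curve }C\,.$$
\end{lemma}
\begin{proof}
Let $c=n-d$. Renumber the derivations so that $\partial_1,\dots,\partial_c$ are
those of Lemma~\ref{L:diff}~(i) for $V$. We regard $\Z_{\geq0}^c$ as the set of
multi-indices involving only these derivations, and give it the graded
lexicographic order. (If $c=0$, this set consists of the zero multi-index.) Put
$l=\beta k$ and $j=2Tm$, and fix a rational number $t$ with $\eps-\eta<t<\eps$.
Note that $t>0$. In what follows $X$, $L$, $V$ and $t$ are fixed, and $o(1)$
refers to $k\to\infty$.

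\smallskip
\emph{Step 1. A large space of sections of low order along $V$.}
For $0\neq g\in H^0(Y,mL)$ let $\lambda(g)$ be the smallest $a\in\Z_{\geq0}^c$
with $\partial^ag|_V\neq0$. By Lemma~\ref{L:diff},
$$|\lambda(g)|=\ord_Vg\leq wm\leq Tm\,.$$
Let $\Lambda$ be the set of values of $\lambda$. This is the leading exponent
construction familiar from the theory of Okounkov bodies (\cite{LM}).

By the Leibniz rule, the sections with $\lambda(g)\geq a$, together with $0$,
form a $K$-subspace. On this subspace the map
$g\mapsto\partial^ag|_V\in H^0(V,mL)$ is $K$-linear, and its kernel is given by
the condition $\lambda(g)>a$. Hence
$h^0(Y,mL)\leq|\Lambda|\,h^0(V,mL)$. Since $L^n\geq1$ and $\deg V\leq D$, we get
$$|\Lambda|\geq\Bigl(\frac{d!}{n!\,D}-o(1)\Bigr)m^c\,.$$
For every $a\in\Lambda$ choose a section $g_a$ with $\lambda(g_a)=a$.

The divisor $A=\pi^*L-tE$ on the blow up of $Y$ at the marked points is ample. If
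$\overline V$ is the strict transform of $V$, then
$A^d\cdot\overline V=\deg V-t^d\mu(V)\geq1/Q$. By Serre vanishing all sections of
$kA$ on $\overline V$ extend. So there is a $K$-subspace
$\Sigma\subseteq H^0(Y,kL)$ with the following properties: its elements have
order at least $tk$ at each $x_i$, no nonzero element vanishes on $V$, and
$$\dim\Sigma\geq\Bigl(\frac{1}{d!\,Q}-o(1)\Bigr)k^d\,.$$
Put $U=\sum_{a\in\Lambda}g_a\Sigma\subseteq H^0(Y,qL)$. Consider
$\sigma=\sum_ag_as_a$ with $s_a\in\Sigma$ not all zero, and let $a$ be the
smallest index with $s_a\neq0$. Then
$$\partial^a\sigma|_V=(\partial^ag_a)\,s_a|_V\neq0\,.$$
Therefore the sum defining $U$ is direct, and every nonzero $\sigma\in U$ has
$\ord_V\sigma\leq Tm$. All elements of $U$ have order at least $tk$ at each $x_i$,
and
\begin{equation}\label{E:dimU}
\dim U\geq\Bigl(\frac{1}{n!\,DQ}-o(1)\Bigr)m^ck^d\,.
\end{equation}

\smallskip
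\emph{Step 2. Linear conditions along a divisor.}
Let $V^\circ\subseteq V$ be a dense open subset along which $V$ and $Y$ are smooth
and $\partial_1,\dots,\partial_c$ induce a basis of the normal bundle of $V$.
Since $lL$ is base point free, we can choose $0\neq f\in H^0(X,lL)$ which does not
vanish identically on any irreducible component of $V\setminus V^\circ$. As $f$ is
pulled back from $X$, it is annihilated by all the $\partial_i$ and does not vanish
at the marked points. Every component of $V\cap\{f=0\}$ has dimension $d-1$ and
thus meets $V^\circ$.

Put $G=f\cdot H^0(V,(q-l)L)\subseteq H^0(V,qL)$. Since $q\leq2k$ and
$2^{d-1}/(d-1)!\leq2$, the codimension of $G$ is
$$\frac{\deg V}{d!}\bigl(q^d-(q-l)^d\bigr)+o(k^d)\leq\bigl(2D\beta+o(1)\bigr)k^d\,.$$
For $0\leq i\leq j$ define
$$U_i=\{\sigma\in U\,|\,\partial^a\sigma|_V\in G\text{ for all }
a\in\Z_{\geq0}^c\text{ with }|a|<i\}\,.$$
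By the Leibniz rule $U_i$ is a $K$-subspace, and for $|a|=i$ the map
$\sigma\mapsto\partial^a\sigma|_V\bmod G$ is $K$-linear on $U_i$. There are at most
$j^c$ multi-indices $a\in\Z_{\geq0}^c$ with $|a|<j$. So the codimension of $U_j$ in
$U$ is at most
$$(2T)^n\bigl(2D\beta+o(1)\bigr)m^ck^d=\Bigl(\frac{1}{2\,n!\,DQ}+o(1)\Bigr)m^ck^d\,.$$
By \eqref{E:dimU} there is a nonzero $\sigma\in U_j$. We show that it has the
required order along small curves.

\smallskip
\emph{Step 3. All derivatives of $\sigma$ of order less than $j$ are divisible by
$f$ on the normalization of $V$.}
Let $\xi$ be a generic point of $V\cap\{f=0\}$, and let $\p$ be the ideal of $V$ in
$\OO_{Y,\xi}$. We prove by induction that $\sigma\in(f)+\p^i$ for $0\leq i\leq j$.
Suppose that $i<j$ and $\sigma=f\rho+\sigma'$ with $\sigma'\in\p^i$. For
$a\in\Z_{\geq0}^c$ with $|a|=i$ we have
$$\partial^a\sigma'=\partial^a\sigma-f\,\partial^a\rho\in(f)+\p\,.$$
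Since $\xi\in V^\circ$, the module $\p^i/\p^{i+1}$ is free over $\OO_{V,\xi}$. It has
a monomial basis in which the coordinates of $\sigma'$ are the classes of
$\partial^a\sigma'/a!$. These coordinates are divisible by $f$, so
$\sigma'\in f\p^i+\p^{i+1}$. This completes the induction.

Thus $\sigma\in(f)+\p^j$. All $nr$ derivations annihilate $f$, and hence
$\partial^b\sigma\in(f)+\p$ for \emph{every} $b\in\Z_{\geq0}^{nr}$ with $|b|<j$. So
the rational section $(\partial^b\sigma)/f$ of $(q-l)L|_V$ is regular where
$f\neq0$ and at all the points $\xi$. Its pull-back to the normalization $V^\nu$ is
regular in codimension $1$, and therefore regular.

\smallskip
\emph{Step 4. Restriction to a small curve.}
Let $C$ be a small curve, let $|b|<j$, and suppose that $\partial^b\sigma|_C\neq0$.
The section $f$ does not vanish identically on $C$, because $C$ is marked. Some
curve in $V^\nu$ maps finitely onto $C$. By Step~3, $(\partial^b\sigma)/f$ is then a
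nonzero regular section of $(q-l)L$ on the normalization of $C$. At each marked
point $\partial^b\sigma$ has order at least $tk-j$ and $f$ is a unit. Comparing
degrees, we get $(q-l)\deg C\geq(tk-j)\mu(C)$, that is,
$$(1+\alpha-\beta)\,\frac{\deg C}{\mu(C)}\geq t-\eta>\eps-2\eta\,.$$
On the other hand, $\alpha\leq\beta/2$ and $\eps\beta/2\geq\beta/(2T)=4\eta$. So the
left hand side is less than
$$(1-\beta/2)(\eps+\eta)\leq\eps-3\eta\,,$$
a contradiction. Hence $\partial^b\sigma|_C=0$ for all $|b|<j$, and
$\ord_C\sigma\geq j$ by Lemma~\ref{L:diff}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:descent}]
Let $\sigma$ be as in Lemma~\ref{L:section}, and put
$p=\lfloor(Tm-1)/n\rfloor$. For large $k$ we have $p\geq m/(2n)$, and so
$q/p\leq4n/\alpha$. For $0\leq\nu\leq n$ define
$$Z_\nu=\{y\in V\,|\,\partial^b\sigma(y)=0\text{ for all }|b|\leq Tm+\nu p\}\,.$$
By Lemmas~\ref{L:diff} and~\ref{L:section},
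$V\supsetneq Z_0\supseteq\dots\supseteq Z_n$, and $Z_n$ contains all small curves.

Given a small curve $C$, choose irreducible components $W_\nu$ of $Z_\nu$ with
$C\subseteq W_n\subseteq\dots\subseteq W_0$. Two consecutive ones coincide, say
$W=W_\nu=W_{\nu+1}$. The subvariety $W$ is marked and lies in $Z_{\nu+1}$. By
Lemma~\ref{L:diff}, each of the sections defining $Z_\nu$ has order at least $p$
along $W$ in $Y$. Its restriction to $V$ then lies in the $p$th power of the maximal
ideal of $\OO_{V,W}$. Lemma~\ref{L:Bezout} gives $\deg W\leq D'$.

The sets $Z_\nu$ do not depend on $C$, so only finitely many subvarieties $W$ arise
in this way. Since $\eps(V)=\eps$, there is a sequence of small curves whose ratios
$\deg C/\mu(C)$ tend to $\eps$. One of the subvarieties $W$ contains infinitely many
terms of this sequence, and then $\eps(W)=\eps$.
\end{proof}

Now fix $n$, $r$ and $T$. Consider all $n$-dimensional pairs $(X,L)$ with
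$1/T\leq\eps\leq w\leq T$ which have a marked subvariety $V$ such that
$$1\leq\dim V\leq d\,,\qquad\deg V\leq D\,,\qquad\eps(V)=\eps\,.$$
We denote by $\A(d,D)$ the set of their Seshadri constants $\eps$. In particular,
$\A(0,D)=\emptyset$. By \eqref{E:nef}, any such $V$ satisfies $\mu(V)\leq DT^n$, and
the number
$$\rho(V)=\bigl(\deg V/\mu(V)\bigr)^{1/\dim V}$$
is at least $\eps$. It belongs to the finite set
$$F(D)=\{(v/\mu)^{1/e}\,|\,v,\mu,e\in\Z_{>0},\ v\leq D,\ \mu\leq DT^n,\ e\leq n\}\,.$$
\begin{lemma}\label{L:local}
For every real $\tau$, every $d\geq1$ and every $D$ there are $\gamma>0$ and $D'$
such that
$$\A(d,D)\cap(\tau,\tau+\gamma)\subseteq\A(d-1,D')\,.$$
If $\tau\notin F(D)$, the interval can be replaced by $(\tau-\gamma,\tau+\gamma)$.
\end{lemma}
\begin{proof}
Choose $\gamma\leq1$ so that $(\tau-2\gamma,\tau+2\gamma)$ contains no point of
$F(D)$ except possibly $\tau$. Let $\eps\in\A(d,D)$ lie in the interval in question,
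and let $V$ be a corresponding subvariety, of dimension $e$. In both cases
$\rho(V)>\tau-\gamma$ and $\rho(V)\neq\tau$. Hence
$\rho(V)\geq\tau+2\gamma>\eps+\gamma$, and
$$\deg V-\eps^e\mu(V)=\mu(V)\bigl(\rho(V)^e-\eps^e\bigr)
\geq\bigl(\rho(V)-\eps\bigr)^e\geq\gamma^n\,.$$
It remains to apply Proposition~\ref{P:descent} with an integer $Q\geq\gamma^{-n}$.
\end{proof}

We can now finish the proof of Theorem~\ref{T:DCC}. Induction on $d$, using
Lemma~\ref{L:local}, shows that for all $d$ and $D$:
\begin{description}
\item[(a)] for every real $\tau$, some interval $(\tau,\tau+\gamma)$ is disjoint from
$\A(d,D)$;
\item[(b)] every point $\tau$ of the closure of $\A(d,D)$ satisfies $\tau^e\in\Q$ for
some $1\leq e\leq n$;
\item[(c)] the $d$th derived set of $\A(d,D)$ is empty.
\end{description}
For (c), note that near any point outside $F(D)$ the set $\A(d,D)$ is contained in
some $\A(d-1,D')$. So its $(d-1)$st derived set lies in the finite set $F(D)$.

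Let $M$ be a positive integer and put $T=2^{n-1}rM$. Suppose that $\dim X=n$,
$\eps\leq M$ and $\eps\notin\sesh_{n-1,1}$. By Lemma~\ref{L:width} and
\eqref{E:width} we have $1/T\leq\eps\leq w\leq T$ and $\deg Y\leq T^n$. Taking $V=Y$,
we obtain
$$\sesh_{n,r}\cap(0,M]\subseteq\sesh_{n-1,r}\cup\sesh_{n-1,1}\cup\A(n,T^n)\,.$$
By induction on $n$, for all $r$ simultaneously, $\sesh_{n,r}$ has properties (a) and
(b), and its $n$th derived set is empty. Property (a) is DCC. The closure of
$\sesh_{n,r}\cap(0,M]$ is then a compact well-ordered set with empty $n$th derived
set, so its order type is less than $\omega^n$. As $M$ is arbitrary, the order type of
$\sesh_{n,r}$ is at most $\omega^n$.\qed

\section{The gap to the right of a rational number}\label{S:gap}
The bound $D'$ in Proposition~\ref{P:descent} is polynomial in $T$, $D$ and $Q$, and
the proposition can be applied at most $n$ times in succession. This leads to a
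one-sided inequality of Liouville type.
\begin{theorem}\label{T:gap}
Let $a$, $b$ be positive integers and let $\eps\in\sesh_{n,r}$. If $\eps>a/b$, then
$$\eps-\frac ab>(2^{n+1}rab)^{-(2n+2)^{n+2}}\,.$$
\end{theorem}
\begin{proof}
Put $\tau=a/b$. We may assume that $\eps<\tau+1\leq2a$. The right hand side decreases
with $n$ and with $r$. So by induction on $n$ and Lemma~\ref{L:width} we may also
assume that $\dim X=n$ and $w\leq2^{n-1}r\eps$. Put
$$T=2^nra\,,\qquad B=2Tb=2^{n+1}rab\,,\qquad Q=B^n\,.$$
Then $1/T\leq\eps\leq w\leq T$, and $B\geq4n$. For the constants \eqref{E:constants} we
find
$$\frac{4n}{\alpha}=4n\cdot16\cdot n!\,(2T)^{n+2}QD^2\leq B^{3n+5}D^2\,.$$
Hence $D'\leq D^{2n+2}$ whenever $D\geq B^{8n^2}$. Define $D_0=B^{8n^2}$ and
$D_{i+1}=D_i^{2n+2}$. Note that $\deg Y\leq T^n\leq D_0$.

Suppose that $\eps-\tau\leq D_{n-1}^{-2}$. Let $V$ be a marked subvariety of dimension
$d\geq1$ and degree at most $D_{n-1}$. By \eqref{E:nef} the number
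$\deg V-\tau^d\mu(V)$ is positive, and so it is at least $b^{-n}$. Also
$\mu(V)\leq D_{n-1}T^n$, and therefore
$$\mu(V)(\eps^d-\tau^d)\leq D_{n-1}T^n\cdot nT^{n-1}(\eps-\tau)
\leq\frac{B^{2n+1}}{D_0}\leq B^{-n}\leq\frac{1}{2b^n}\,.$$
It follows that $\deg V-\eps^d\mu(V)\geq1/(2b^n)\geq1/Q$.

We can thus apply Proposition~\ref{P:descent} with $D=D_0,\dots,D_{n-1}$ in turn,
starting from $V=Y$. This produces a chain $Y\supsetneq V_1\supsetneq\dots\supsetneq
V_n$ of subvarieties of positive dimension, which is impossible. Hence
$$\eps-\tau>D_{n-1}^{-2}=B^{-16n^2(2n+2)^{n-1}}\geq B^{-(2n+2)^{n+2}}\,.\qedhere$$
\end{proof}

\begin{example}
Take $r=a=b=1$. For an ample Cartier divisor $L$ on any $n$-dimensional projective
variety, either $\eps(L;1)\leq1$ or
$$\eps(L;1)>1+2^{-(n+1)(2n+2)^{n+2}}\,.$$
This is an explicit answer to the second part of Problem~\ref{P:DCC}. We have made no
attempt to optimize the exponent.
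\end{example}

\section{Subvarieties computing the Seshadri constant}\label{S:degree}
By the Nakai--Moishezon criterion for real divisors, due to F.~Campana and
T.~Peternell, a Seshadri constant at a point $x$ equals
$(\deg V/\mult_xV)^{1/\dim V}$ for some subvariety $V$ through $x$ (see \cite{PAG},
Proposition~5.1.9). That argument gives no bound for $\deg V$. At a general point we
obtain a bound which does not depend on the variety.
\begin{theorem}\label{T:degree}
For every $n$ and every real $\tau>0$ there is a number $D(n,\tau)$ with the following
property. If $\dim X\leq n$ and $\eps(L;1)=\tau$, then through a general point
$x\in X$ there passes a subvariety $V$ of dimension $d\geq1$ such that
$$\deg V\leq D(n,\tau)\,,\qquad\deg V=\tau^d\mult_xV\,.$$
\end{theorem}
\begin{proof}
It suffices to find $V$ through a geometric generic point of $X$, over some
algebraically closed extension of $\C$. Indeed, $V$ then spreads out to a family with
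constant degree and multiplicity, whose marked points dominate $X$.

We use induction on $n$ and assume that $\dim X=n$. If $w>2^{n-1}\tau$, the proof of
Lemma~\ref{L:width} gives a subvariety of smaller dimension with the same generic
Seshadri constant. Its geometric generic point is a geometric generic point of $X$,
and we apply the induction hypothesis to this subvariety.

Otherwise put $T=2^{n-1}\lceil\tau\rceil$. Then $1/T\leq\tau\leq w\leq T$ and
$\deg Y\leq T^n$. For marked subvarieties $V$ of dimension $d\geq1$ and degree at most
$D$, the nonnegative number $\deg V-\tau^d\mu(V)$ belongs to a finite set depending
only on $n$, $\tau$ and $D$. So it is either $0$ or at least $1/Q$, where $Q$ depends
only on $n$, $\tau$ and $D$. Start with $V=Y$, and apply Proposition~\ref{P:descent} as
long as this number is nonzero. The process stops after fewer than $n$ steps, at a
subvariety whose degree is bounded in terms of $n$ and $\tau$.
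\end{proof}

\begin{remark}
By Theorem~\ref{T:DCC}, the set $\sesh_{n,1}$ has a least element. The conjecture of
\cite{EKL} predicts that this element is $1$, and our argument does not determine it.
We also do not know whether $\sesh_{n,r}$ can have accumulation points.
Theorem~\ref{T:DCC} shows that any such point is approached only from below and is a
root of a rational number.
\end{remark}

\end{document}
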